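\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\sN}{\mathsf N}
\newcommand{\sO}{\mathsf O}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}

\begin{center}
\textbf{\large Finite time pinch-off of the contact line for the thin film equation in the case of partial wetting.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the free boundary problem for the thin film equation with quadratic mobility and constant nonzero contact angle on a plane has solutions whose contact line becomes singular in finite time. A connected droplet with smooth boundary stays embedded and the film does not rupture, but the neck of the droplet shrinks to a point and the wetted set falls into two pieces. The neck closes faster than at the self-similar rate. Its blow-up profile is the double hairpin solution of the one-phase Bernoulli problem.
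\end{abstract}

\section{Introduction.}

This paper concerns the breakdown of smooth solutions of the problem
\begin{gather}
h_t+\dv(h^2\nabla\Delta h)=0,\quad h>0\qquad\text{in }\Omega(t)\subset\mathbb R^2,\label{1.1}\\
h=0,\quad|\nabla h|=1\quad\text{on }\partial\Omega(t),\qquad h(\cdot,0)=h_0.\label{1.2}
\end{gather}
It is the lubrication model for a droplet with Navier slip and a fixed contact angle. Both $h$ and the wetted set $\Omega(t)$ are unknown.

In one dimension, weak solutions with nonzero contact angle were constructed in \cite{O,BGK,Me}, and Kn\"upfer \cite{Kn} proved well-posedness. Degtyarev \cite{D} proved in every dimension that there is a unique classical solution for a short time; see \cite{GP} for the zero contact angle. These results leave open whether the contact line can lose its smoothness, a question which does not arise in one dimension. The breakup of liquid bridges on a substrate is a familiar phenomenon, but as far as we know no such singularity has been constructed for a thin film equation with a contact line. The known results on film breakup concern the height of a one-dimensional film. They treat forced problems \cite{BBD,CENV} and, very recently, the unforced equation with mobility $h^n$, $0<n<1$ \cite{HJ}. For surface diffusion, pinch-off through a conical neck was obtained by Wheeler \cite{Wh}.

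By a \emph{solution} on $[0,T)$ we mean bounded domains $\Omega(t)$ with embedded $C^1$ boundaries and functions $h(t)\in C^1(\overline{\Omega(t)})$, both continuous in $t$ in the $C^1$ sense, with the following properties. For $t>0$ the function $h$ is smooth in $\Omega(t)$, relations \eqref{1.1}, \eqref{1.2} hold pointwise, and the dissipation $\int h^2|\nabla\Delta h|^2dy$ is integrable on $[0,T']$ for every $T'<T$. The classical solutions of \cite{D} are of this kind.

Let $H$ be the \emph{double hairpin} of Hauswirth, H\'elein and Pacard \cite{HHP}. It is the positive harmonic function on $\Omega_H=\{|y_1|<\frac\pi2+\cosh y_2\}$ with $H=0$ and $|\nabla H|=1$ on the boundary. We call a function \emph{symmetric} if it is even in $y_1$ and in $y_2$.

\begin{theorem}\label{T1}
There are a time $T<\infty$ and a symmetric datum $h_0$, which is defined on a simply connected domain with $C^\infty$ boundary and satisfies the hypotheses of \cite{D}, such that \eqref{1.1}, \eqref{1.2} has a unique solution on $[0,T)$. This solution has the following properties.

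(i) There is a function $a$ with $0<a(t)\le C(T-t)^{99/100}$ such that $a(t)^{-1}h(a(t)y,t)\to H(y)$ as $t\to T$, locally in $C^1$ up to the free boundary.

(ii) For all $t<T$ we have $|\nabla h|\le C$ and $h\ge c\operatorname{dist}(y,\partial\Omega(t))$.

(iii) The functions $h(t)$, extended by zero, converge uniformly to a function $h(T)$. The set $\{h(T)>0\}$ consists of two $C^1$ Jordan domains whose closures meet only at the origin.
\end{theorem}

Thus the neck has width $(\pi+2+o(1))a(t)$, and the supremum of the curvature of the contact line is at least $c(T-t)^{-99/100}$. The self-similar rate would be $(T-t)^{-1/2}$. By uniqueness, the solution of \cite{D} with datum $h_0$ coincides with ours as long as it exists, so it cannot be continued to the time $T$. We do not study the weighted H\"older norms of \cite{D} for $t<T$. The datum is selected from a one-parameter family, and we do not claim that the singularity is stable.

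The idea is to join two approaching droplets by a small hairpin. Such a neck is an unstable equilibrium. It stays in balance only if its size follows the distance between the droplets, and then it has to disappear when they meet. We detect the instability by the sign of the second variation of the energy evaluated at the velocity, and we remove it by Wa\.zewski's shooting argument. The velocity is estimated by a blow-up argument in the manner of \cite{Si}. The last difficulty is to show that the contact line does not touch itself elsewhere first. For the mobility $h^2$ the perturbation caused by the neck scales like the curvature of the droplets. We use its sign, which comes from a boundary kernel with nonnegative Fourier transform.

The hairpin was characterised in \cite{KLT,Tr} and identified as the model for necks of planar free boundaries in \cite{JK}. The computation of its index by the Gauss map is taken from \cite{BK}. Singularities modelled on a stationary solution, and flows with a shrinking catenoidal neck, are known for mean curvature flow \cite{Ve,CS}.

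Section \ref{s2} collects the properties of the hairpin. In Section \ref{s3} we pass to fixed domains, and in Section \ref{s4} we prove local solvability. The initial data are constructed in Section \ref{s5}. Section \ref{s6} contains estimates which are uniform in the size of the neck. A model problem is studied in Section \ref{s7} and is used in Section \ref{s8} to locate the contact line. Theorem \ref{T1} is proved in Section \ref{s9}.

\section{Auxiliary assertions.}\label{s2}

Throughout, $\eps=1/100$ and $\beta=1-\eps$. We write $\|\cdot\|_q$ for the $L^q$ norm and $\|\cdot\|=\|\cdot\|_2$. The function $\chi$ is smooth, even and nonincreasing on $[0,\infty)$, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. We put $\chi_r(x)=\chi(|x|/r)$.

On the strip $\{\zeta=s+i\vartheta:|\vartheta|<\pi/2\}$ the hairpin is given by
\[
y_2+iy_1=\zeta+\sinh\zeta,\qquad H=\cosh s\cos\vartheta .
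\]
Its Gauss map $H_{y_2}-iH_{y_1}=\tanh(\zeta/2)$ is a conformal map onto the unit disc $\mathbb D$. For large $|y|$ the function $H$ continues analytically to $y_2\ge0$, and
\begin{equation}\label{2.1}
H=y_2-\log(2|y|)+O(|y|^{-1}\log|y|),
\end{equation}
with the corresponding bounds for derivatives.

The energy is $E=\frac12\int_{\{h>0\}}(|\nabla h|^2+1)$. Its second variation at $H$ in the direction $e=\delta h$, transplanted by the Gauss map, is (see \cite{BK})
\[
Q_H(e)=\int_{\mathbb D}|\nabla e|^2-\int_{\partial\mathbb D}e^2 .
\]
The linearised boundary condition is $\partial_re=e$ on $\partial\mathbb D$. Let $\cH$ be the space of symmetric functions in $H^1(\mathbb D)$, which we also regard as functions on $\Omega_H$. Functions with bounded support in $\overline\Omega_H$ are dense in $\cH$, because points have zero capacity.

\begin{lemma}\label{L2}
(a) The form $Q_H$ has trivial kernel in $\cH$. There is a symmetric $\ell\in C_0^\infty(\Omega_H)$ such that $Q_H(e)>0$ whenever $e\in\cH\setminus\{0\}$ and $\int e\ell\,dy=0$.

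(b) There is a symmetric function $U=U_1+U_2H^2\log H$, with $U_i$ smooth in $\overline\Omega_H$ and of bounded support, which satisfies the linearised boundary condition and for which $e_*=-\dv(H^2\nabla\Delta U)\in\cH$ and $Q_H(e_*)<0$.

(c) Let $h$ be a symmetric positive harmonic function, $C^1$ up to the boundary, on an immersed domain which is symmetrically bi-Lipschitz equivalent to $\Omega_H$. Suppose that $h=0$ and $|\nabla h|=1$ on the boundary, that $|\nabla h|$ is bounded, and that $|\nabla h|\ge1/2$ outside a compact set. Then $h=aH(\cdot/a)$ for some $a>0$.
\end{lemma}

\begin{proof}
(a) The Steklov eigenvalues of the disc in the symmetric class are $0,2,4,\dots$. Hence the kernel is trivial, and $Q_H$ is coercive on $\{\int_{\partial\mathbb D}e=0\}$. Coercivity persists if the functional $\int_{\partial\mathbb D}e$ is replaced by one which is close to it in $\cH^*$. The functionals $\int e\ell$ are dense in $\cH^*$.

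(b) Take $e_0=\chi(s/S_0)$ with $S_0$ so large that $Q_H(e_0)<0$. Since $H$ is harmonic, $\dv(H^2\nabla P)=H\Delta(HP)$. Solve the Dirichlet problem $\Delta(HP)=e_0/H$ with $HP\to0$ as $|s|\to\infty$. Solving by a formal series at the boundary and removing the smooth remainder, we find $P=g_1\log H+g_2$, where $g_i$ are smooth and $g_1$ has bounded support. Separation of variables gives $P=O(e^{-2|s|})$ for large $|s|$, with all derivatives.

Replace $P$ by $\chi(s/S_1)P$. This changes $\dv(H^2\nabla P)$ by $O(e^{-2S_1})$ in $\cH$. Next solve $-\Delta U=P$ with $\partial_rU=U$ on $\partial\mathbb D$, which is possible by (a). A formal series shows again that $U$ has the stated form, and $U$ is smooth near $\pm1\in\partial\mathbb D$. Finally multiply $U$ by $\chi(s/S_2)$ with $S_2\gg S_1$. This preserves the boundary condition and changes $\dv(H^2\nabla\Delta U)$ by $O(e^{-2S_2})$.

(c) This is a case of \cite{KLT,Tr}; we give the short proof. The domain is quasiconformally, hence conformally, equivalent to the strip, with its ends at $s=\pm\infty$ and with the symmetries preserved. Thus $h=a\cosh s\cos\vartheta$. The holomorphic function $g=h_{y_2}-ih_{y_1}$ satisfies $g\,d(y_2+iy_1)=a\sinh\zeta\,d\zeta$. So $\log|g/\tanh(\zeta/2)|$ is a bounded harmonic function which vanishes on the boundary, and it is zero. By symmetry, $y_2+iy_1=a(\zeta+\sinh\zeta)$.
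\end{proof}

\section{Reduction of the problem to fixed domains.}\label{s3}

We use a family of transformations of Hanzawa type \cite{Ha}, indexed by a small length $\alpha$, and we call them charts. By symmetry we describe only the upper half of the droplet.

Fix a smooth bounded convex domain $\Omega_0\subset\{x_2>0\}$, even in $x_1$, which contains the half-disc $B_2^+$. Fix a smooth function $k_0>0$ on $\Omega_0$, even in $x_1$, with $k_0=x_2$ in $B_2^+$ and with $k_0=0$, $|\nabla k_0|=1$ on $\partial\Omega_0$. For a large $R$ put
\[
k=k_0+\chi_{R\alpha}\big(\alpha H(x/\alpha)-x_2\big),\quad\Omega=\{x\in\Omega_0:k>0\},\quad\varrho=|x|+\alpha .
\]
The boundary of $\Omega$ consists of the contact line $\Gamma=\{k=0\}$ and the window $\{x_2=0,\ |x_1|<(1+\frac\pi2)\alpha\}$. Reflection across the window gives a smooth surface with boundary, the \emph{double} of $\Omega$. So points of the window count as interior points in local estimates. By \eqref{2.1}, uniformly in $R$ and $\alpha$, the domain $\Omega$ is bi-Lipschitz equivalent to $\Omega_0$, $k\approx\operatorname{dist}(x,\Gamma)$, and $|D^jk|\lesssim\varrho^{1-j}$.

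Put $\sN=\{|x|\le4R\alpha\}$ and $\sO=\{|x|\ge1\}$. The rest of $\Omega$ is the \emph{flat part}. There $k=x_2$.

Let $\chi^0$ be a smooth function of $|\nabla k|$, equal to $1$ for $|\nabla k|\ge\frac12$ and to $0$ for $|\nabla k|\le\frac14$. Put $\xi=-\chi^0\nabla k/|\nabla k|^2$. A function $u$ on $\Omega$ defines a droplet by
\[
h\circ\Phi=k+(1-\chi^0)u,\qquad\Phi=x+u\xi .
\]
Let $G(x,u)$ be the Jacobian of the map $(x,u)\mapsto(x+u\xi,\,k+(1-\chi^0)u)$, so that $G(x,0)=1$. We take $w=\int_0^uG(x,u')du'$ as the unknown. With $J=\det D\Phi$, variations are then related by
\begin{equation}\label{3.1}
\delta w=J\,(\delta h)\circ\Phi .
\end{equation}
We call $w$ \emph{admissible} if $\nn w:=\sup(|w|/\varrho+|\nabla w|)\le\delta$. Here $\delta$ is a small number which does not depend on $R$. For admissible $w$ the map $\Phi$ is bi-Lipschitz on $\Omega$. The upper half of the droplet may still cross the axis $y_2=0$; this is excluded only in Section \ref{s8}.

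Define $L(x,w,z)$ and $A(x,w,z)$, where $z$ stands for $\nabla w$, by
\[
L=\tfrac12J\,(|\nabla h|^2+1)\circ\Phi,\qquad A=(h\circ\Phi/k)^2J\,D\Phi^{-1}D\Phi^{-T},
\]
and put $E(w)=\int_\Omega L$. At $w=0$ we have $J=1+\xi\cdot z$ and $\nabla h=\nabla k+z/J$. Hence
\begin{equation}\label{3.2}
|L_{zz}-I|+|A-I|\lesssim\delta .
\end{equation}
Each derivative of $L$ or $A$ with respect to $x$ or $w$ costs a factor $\varrho^{-1}$. In the flat part $h(x_1,x_2-w)=x_2$, the matrix $A$ depends only on $z$, and $L=1+|z|^2/(2-2z_2)$.

Put $P=-(\Delta h)\circ\Phi$, $v=w_t$, $F=k\nabla P$, and $\cV=\{\varphi\in L^2:k\nabla\varphi\in L^2\}$. By \eqref{3.1}, problem \eqref{1.1}, \eqref{1.2} becomes
\begin{align}
\int P\varphi&=E'(w)\varphi=\int(L_z\cdot\nabla\varphi+L_w\varphi),&&\varphi\in H^1,\label{3.3}\\
\int v\varphi&=-\int k^2A\nabla P\cdot\nabla\varphi,&&\varphi\in\cV.\label{3.4}
\end{align}
The condition $|\nabla h|=1$ is the natural boundary condition in \eqref{3.3}. Finite dissipation means that $F\in L^2_tL^2_x$. It excludes a boundary term in \eqref{3.4}, since cutting off a smooth $\varphi$ at the distance $s$ from $\Gamma$ produces an error $O(\sqrt s\,\|F\|)$.

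We fix $R$ large and then $\kappa$ small, so that for $|\alpha/a-1|\le2\kappa$ the hairpin $aH(\cdot/a)$ is represented in $\{|x|\le1\}$ by a function $w_H$ with $\nn{w_H}\le\delta/4$. In the flat part $w_H<0$, and $w_H\sim-a\log(2|x|/a)$ for $|x|\gg a$. From now on constants may depend on $\delta,R,\kappa$. We write
\[
v_*=|\nabla v|+\varrho^{-1}|v|\mathbf 1_{\sN\cup\sO},\qquad X=\|v_*\|.
\]
Note that $|A_t|\lesssim v_*$ and $|E'''(w)(v,v,v)|\lesssim\int v_*^3$.

\begin{lemma}\label{L3}
Let $w$ be admissible. Let $B$ be the intersection of $\Omega$ with a ball of radius $s\le c\varrho$. In (b) and (c) the norms on the left are taken over $B$, and those on the right over a fixed multiple of $B$.

(a) If \eqref{3.4} holds, then $\|P-\overline P\|_q+\|F\|_q\lesssim\|v\|_q$ for $q=2,4,400$, where $\overline P$ is the mean of $P$.

(b) If \eqref{3.3} holds, then $|\overline P|\lesssim1$ and $s^{1/2}\|D^2w\|_4\lesssim s^{1/2}\|P\|_4+1$. In the flat part the last term can be replaced by $s^{-1}\|\nabla w\|$.

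(c) If $\int\Pi\varphi=E''(w)(v,\varphi)$ for all $\varphi$, then
\begin{gather*}
\|\Pi\|\lesssim\min\{1,s/\textstyle\sup_Bk\}\|k\nabla\Pi\|+s^{-1}\|v_*\|,\\
\|v_*\|_4\lesssim s^{1/2}\|k\nabla\Pi\|+s^{-1/2}\|v_*\|,\qquad\|\nabla v\|^2\lesssim\|\Pi\|\|v\|+s^{-2}\|v\|^2 .
\end{gather*}

(d) Locally in the flat part, with constants depending on the scale-invariant $W^{2,4}$ norm of $w$, the equations in (c) and (a) imply
\[
\|k\nabla(L_{zz}\nabla v)\|\lesssim\|k\Pi\|+\|\nabla v\|,\qquad\|\nabla(k^2A\nabla P)\|\lesssim\|v\|+\|F\|.
\]
\end{lemma}

\begin{proof}
On a Lipschitz domain, $\|\varphi-\overline\varphi\|\lesssim\|\operatorname{dist}(\cdot,\partial\Omega)\nabla\varphi\|$ \cite{BS}. Hence $\|\varphi-\overline\varphi\|\lesssim\|k\nabla\varphi\|$, both on $\Omega$ and locally. This gives (a) for $q=2$.

For larger $q$ let $\overline P=0$ and test \eqref{3.4} with truncations of $|P|^{q-2}P$. We get $\|k\nabla|P|^{q/2}\|^2\lesssim\|v\|_q\|P\|_q^{q-1}$. The inequality just quoted, applied to $|P|^{q/2}$, yields $\|P\|_q\lesssim\|v\|_q+\|P\|_{q/2}$, and interpolation removes the last term. On a Whitney ball, that is, a ball of radius $ck$, the interior $W^{1,q}$ estimate and \eqref{3.2} give $\|F\|_q\lesssim\|P\|_q+\|v\|_q$. Summation proves (a).

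In (b), take $\varphi=1$ to bound $\overline P$. The second estimate is the standard one for a conormal problem with coefficients close to the identity; it follows from tangential difference quotients.

In (c), the oscillation of $\Pi$ is bounded by the Poincar\'e inequality or by its weighted form above. Its mean is bounded by testing with a bump function. The other two estimates are the local $W^{1,4}$ estimate and the Caccioppoli inequality for the conormal problem. Finally, (d) is the sum of the interior $H^2$ estimates over Whitney balls.
\end{proof}

\section{Local solvability and a local estimate.}\label{s4}

Put $\Pi=P_t$. Differentiation of \eqref{3.3}, \eqref{3.4} gives
\begin{equation}\label{4.1}
\int\Pi\varphi=E''(w)(v,\varphi),\qquad v_t=\dv\big(k^2A\nabla\Pi+k^2A_t\nabla P\big).
\end{equation}
Let $m$ be a smooth weight which is constant on $\sN$ and on $\sO$. Put
\[
Q_m=\int m\big(L_{zz}\nabla v\cdot\nabla v+2vL_{zw}\cdot\nabla v+L_{ww}v^2\big),\qquad Q=Q_1 .
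\]
Taking $\varphi=mv_t$ in \eqref{4.1}, we obtain formally
\begin{equation}\label{4.2}
\tfrac12Q_m'=-\int k^2(A\nabla\Pi+A_t\nabla P)\cdot\nabla\big(m\Pi-\nabla m\cdot L_{zz}\nabla v\big)+O\Big(\int mv_*^3\Big).
\end{equation}
In the next proposition $\alpha$ is fixed. We work on the double of $\Omega$ and assume no symmetry.

\begin{proposition}\label{P4}
Let $\nn{w_0}<\delta$, and let $w_0$ satisfy \eqref{3.3}, \eqref{3.4} with some $P_0\in\cV$ and $v_0\in H^1$. Then there is an admissible solution on an interval $[0,T]$ with
\[
v\in C([0,T];H^1)\cap L^2(0,T;W^{1,4}),\qquad\Pi\in L^2(0,T;\cV),
\]
and it satisfies \eqref{4.2}. The time $T$ and these norms are controlled by $\alpha$, $\delta-\nn{w_0}$ and $\|v_0\|_{H^1}$. Every admissible solution $\tilde w$ with $\tilde P\in L^2(0,T;\cV)$ satisfies
\[
\sup_t\|\tilde w-w\|_{H^1}\le C\|\tilde w(0)-w_0\|_{H^1}.
\]
\end{proposition}

\begin{proof}
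\emph{Existence.} Extend $L$ and $A$ to all $(w,z)$, keeping \eqref{3.2} and keeping the derivatives of $L$ of order at least two, and those of $A$, bounded. For a small step $\tau$ let $w^j$ minimise $E(w)+|w-w^{j-1}|^2/(2\tau)$. Here $|\cdot|$ is the norm dual to $(\int k^2A(w^{j-1})\nabla\varphi\cdot\nabla\varphi)^{1/2}$.

Then $v^j=(w^j-w^{j-1})/\tau$ and $P^j=E'(w^j)$ satisfy \eqref{3.4} with the matrix $A(w^{j-1})$. Also $\Pi^j=(P^j-P^{j-1})/\tau=B^jv^j$, where $B^j$ is the mean of $E''$ over the segment $[w^{j-1},w^j]$. Choose $\Lambda$ so that $B^j+\Lambda$ is coercive on $H^1$. Put $y_j=(B^j+\Lambda)(v^j,v^j)$, $d_j=\|k\nabla\Pi^j\|$, and $y_0=(E''(w_0)+\Lambda)(v_0,v_0)$.

Subtract consecutive equations and test with $\Pi^j+\Lambda v^j$. We have
\[
|(B^j-B^{j-1})(\varphi,\varphi)|\lesssim\tau\int(v^j_*+v_*^{j-1})\varphi_*^2,\qquad\|k\nabla P^j\|_4^2\lesssim y_j .
\]
So the error terms are products of $\|v_*^{j-1}\|_4^2$ with $y_{j-1}$, $y_{j-1}^{1/2}$ or $y_j^{1/2}$. Lemma \ref{L3}(c) with a suitable $s$ gives, for $j\ge2$,
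\[
y_j-y_{j-1}+2c\tau d_j^2\le c\tau d_{j-1}^2+C\tau(1+y_{j-1})^C(1+y_j).
\]
In the first step the matrix $A$ does not change, and $y_1+2c\tau d_1^2\le y_0+o(1)$ as $\tau\to0$. Hence $y_j$ and $\sum\tau d_j^2$ are bounded on a time interval of controlled length. By Lemma \ref{L3}(b) the $w^j$ are bounded in $W^{2,4}$. So we can pass to the limit. The limit is H\"older continuous in $t$ with values in $C^1$, and it stays admissible for a controlled time. Since $\limsup_{t\to0}Q(t)\le Q(0)$, the velocity is strongly continuous in $H^1$ at $t=0$.

\emph{Stability.} Put $z=\tilde w-w$ and $\mathcal E=E(\tilde w)-E(w)-E'(w)z+\Lambda\|z\|^2\approx\|z\|^2_{H^1}$. The chain rule applies to $E(\tilde w)$, because $E+\Lambda\|\cdot\|^2$ is convex and $\tilde w_t\in L^2\cV^*$. Thus
\begin{align*}
\mathcal E'&=\int(\tilde P-P+2\Lambda z)z_t+\big[E'(\tilde w)-E'(w)-E''(w)z\big]v\\
&\le-c\|k\nabla(\tilde P-P)\|^2+C(1+\|F\|_4^2+X)\|z_*\|_4^2+C\mathcal E .
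\end{align*}
Lemma \ref{L3}(c), applied to $z$ with averaged coefficients, gives $\mathcal E'\le C\mathcal E$.

\emph{The identity.} The computation leading to \eqref{4.2} is legitimate for the difference quotients $(w(t+\tau)-w(t))/\tau$, which are Lipschitz in $t$ with values in $H^1$. They converge to $v$ in $L^2W^{1,4}$, and those of $P$ converge to $\Pi$ in $L^2\cV$. With Lemma \ref{L3}(d) this gives \eqref{4.2} between almost all pairs of times. Restarting the solution and using uniqueness, we see that $v$ is right continuous in $H^1$ at every time. So \eqref{4.2} holds between all times. Then $Q$ is continuous, and hence so is $v$.
\end{proof}

Two charts with close values of $\alpha$ coincide outside $\sN$. By \eqref{3.1} their velocities differ by a change of variables and a factor of class $W^{2,4}$ and $W^{1,4}$ respectively. So their $H^1$ norms are comparable. By uniqueness, a solution has the regularity of Proposition \ref{P4} in every chart in which $\nn w<\delta$.

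In the half-plane, the linearisation of \eqref{4.1} at $w=0$ is
\begin{equation}\label{4.3}
v_t=\dv(x_2^2\nabla\Pi),\qquad\Pi=-\Delta v,\qquad\partial_2v|_{x_2=0}=0 .
\end{equation}

\begin{lemma}\label{L5}
Let $D\subset D'$ be parts of $\Omega$ cut out by circles $|x|=\mathrm{const}$ in the flat part, with $D'$ containing a neighbourhood of $D$. Rescale $(x,t,w)$ to $(x/r,t/r^2,w/r)$ so that $\varrho\approx1$ on $D'$. Put $I'=[t_0-1,t_0]\cap[0,\infty)$ and $I=I'\cap[t_0-\frac12,t_0]$. Suppose that $\|w\|_{W^{2,4}}+\|F\|_4+\|v\|_{H^1}\le K$ on $D'$ for $t\in I'$. Then
\[
\sup_I\|v\|^2_{H^1(D)}+\int_I\|\Pi\|^2_{\cV(D)}\le C\|v(0)\|^2_{H^1(D')}\mathbf 1_{t_0\le1}+C_K\int_{I'}\|v\|^2_{L^2(D')},
\]
where $C$ does not depend on $K$. The same holds in half-balls for solutions of \eqref{4.3} with $v\in L^2H^1$ and $\Pi\in L^2\cV$.
\end{lemma}

\begin{proof}
Take two intermediate cylinders at distance $d$ from each other, and a cut-off $m$ between them. Apply \eqref{4.2} to $Q_m+\Lambda\int mv^2$, with $\Lambda$ chosen to make this quantity coercive.

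By Lemma \ref{L3}(d), the terms containing $\nabla m$ involve $\Pi$ only through $k\nabla\Pi$ and $k\Pi$. Lemma \ref{L3}(c) gives $\|k\Pi\|\lesssim s\|k\nabla\Pi\|+s^{-1}\|v_*\|$, and it controls $\|v_*\|_4$ in the same way. Choose $s$ small in terms of $d$ and $K$. Then all terms except $-\int mk^2A\nabla\Pi\cdot\nabla\Pi$ are bounded by a small multiple of $\|k\nabla\Pi\|^2$ plus $C_Kd^{-C}\|v\|^2_{H^1}$. The last inequality of Lemma \ref{L3}(c) reduces the $H^1$ norm to the $L^2$ norm.

Let $\Psi$ and $\Psi'$ denote the left side of the asserted inequality on the smaller and on the larger cylinder. We have shown that
\[
\Psi\le\tfrac12\Psi'+C\|v(0)\|_{H^1}^2\mathbf 1_{t_0\le1}+C_Kd^{-C}\int\|v\|^2 .
\]
The usual iteration \cite[Lemma V.3.1]{Gi} removes $\Psi'$.
\end{proof}

\section{The initial data.}\label{s5}

We define the size $a$ of the neck by requiring that the mean of $h$ over the disc $B_a(0)$ equals $a$. If $w$ is admissible, the derivative of this mean with respect to the radius is $O(\delta)$. So there is exactly one such $a$ near $\alpha$, and
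\begin{equation}\label{5.1}
|a'|\lesssim X .
\end{equation}
For the hairpin $aH(\cdot/a)$ this definition returns $a$, by the mean value property.

We use all charts with $|\alpha/a-1|\le\kappa$, and we average over them. Fix a smooth $\varpi\ge0$ supported in $(1-\kappa,1+\kappa)$ such that $\langle G\rangle=\int G_\alpha\varpi(\alpha/a)\,d\alpha/\alpha$ is an average. Put
\[
\cQ=\langle\alpha^2Q\rangle,\qquad\cD=\langle\alpha^2\|k\nabla\Pi\|^2\rangle,\qquad b=a^{-2}\int h_t\,\ell(y/a)\,dy .
\]

Let $t_1$ be a small number and take the chart $\alpha=\alpha_0=t_1^2$. The function
\[
\bar u=t-x_1^2-\tfrac12x_2^2\log x_2,\qquad P^0=-\Delta\bar u=\tfrac72+\log x_2,
\]
satisfies $\bar u_t=\dv(x_2^2\nabla P^0)$ and $\partial_2\bar u|_{x_2=0}=0$. It describes a convex contact line advancing towards the axis. Let $\tilde U$ be the variation of $w_H$, for $a=\alpha=1$, which corresponds by \eqref{3.1} to the function $U$ of Lemma \ref{L2}(b). For $|\theta|\le\theta_0$ put
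\[
w_0=\chi_{1/2}w_H-\mu(1-\chi_{2R\alpha})\big(x_1^2+\tfrac12\chi_{1/2}x_2^2\log x_2\big)+\theta\alpha^{1+\beta}\tilde U(x/\alpha)+k\rho ,
\]
where $w_H$ represents $\alpha H(\cdot/\alpha)$.

The smooth function $\rho$ is chosen to satisfy the boundary condition $L_z\cdot\nu=0$. The term $k\rho$ changes only the normal derivative on $\Gamma$, so the boundary values of $\rho$ are given by the implicit function theorem. Near the origin $w_H$ satisfies the boundary condition, and the next two terms satisfy it to first order. The defect is therefore quadratic there. Hence we can take $|D^j\rho|\lesssim(\alpha+|x|^2)\varrho^{-j}$, with $\rho=O(\mu+\alpha\log\frac1\alpha)$ in $C^1$ away from the origin. We fix $\mu>0$ so small that $\nn{w_0}\le\delta/2$ in all relevant charts when $t_1$ is small. Note that $a(0)=(1+o(1))\alpha_0$.

At each scale, $w_0$ has the form $f_1+f_2k^2\log k$ with smooth $f_i$. For such functions $D^2w=O(\log k)$, while $kD^3w$ and $k^2D^4w$ are bounded and H\"older continuous. The velocity $v=\dv(k^2A\nabla P)$ satisfies $\nabla v=O(\log^2k)$, and as an element of $H^1$ it depends smoothly on $f_1,f_2$. In particular Proposition \ref{P4} applies. The corresponding $h_0$ has a $C^\infty$ contact line, and its fourth derivatives multiplied by the square of the distance to that line are H\"older continuous with every exponent below one. So it satisfies the hypotheses of \cite{D} once we know that it is embedded.

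At $w_H$ the pressure and the velocity vanish. At the scale $r\le1/2$, the size of $w_0-w_H$ relative to $r$ is $O(r\log\frac1r+\alpha)$, plus $O(\alpha^\beta)$ when $r\lesssim\alpha$. Put $S_r=\{r\le\varrho<2r\}$. We obtain
\begin{equation}\label{5.2}
\|\nabla v_0\|_{L^2(S_r)}+r^{-1}\|v_0\|_{L^2(S_r)}\le M_0r^{-\eps},
\end{equation}
with $M_0$ independent of $t_1$. At the scale of the neck the term with $\theta$ dominates. The second variation at a critical point does not depend on the chart. Hence, as $t_1\to0$,
\[
a^{-2\beta}\cQ(0)=c_0\theta^2Q_H(e_*)+o(1),\qquad a^\eps b(0)=\theta\int e_*\ell+o(1),
\]
with a constant $c_0>0$. By Lemma \ref{L2}(a), $\int e_*\ell\ne0$. Fix $\theta_0$ with $c_0\theta_0^2Q_H(e_*)\le-2$. Then there are $\theta_-<0<\theta_+$ such that, at $t=0$,
\begin{equation}\label{5.3}
\begin{gathered}
\cQ>-a^{2\beta}\ \text{ for }\theta_-<\theta<\theta_+,\qquad\cQ=-a^{2\beta}\ \text{ for }\theta=\theta_\pm,\\
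b|_{\theta=\theta_-}\,b|_{\theta=\theta_+}<0 .
\end{gathered}
\end{equation}

\section{Estimates which are uniform in the size of the neck.}\label{s6}

Let $M\ge M_0$ be large. A solution with one of the above data is \emph{$M$-regular} on $[0,T]$, $T\le t_1$, if at each time and in each chart with $|\alpha/a-1|\le\kappa$ it is admissible and
\begin{equation}\label{6.1}
\|\nabla v\|_{L^2(S_r)}+r^{-1}\|v\|_{L^2(S_r)}\le Mr^{-\eps}\qquad\text{for all }r .
\end{equation}
In this section the solution is $M$-regular, and $t_1$ is small in terms of $M$. Implicit constants do not depend on $M$.

By \eqref{6.1} and \eqref{5.1},
\begin{equation}\label{6.2}
X\lesssim Ma^{-\eps},\qquad|a(t)-a(t')|\lesssim(M|t-t'|)^{1/(1+\eps)} .
\end{equation}
So $a\to0$ uniformly as $t_1\to0$. Split $v$ into its parts on $\{\varrho<r\}$ and on $\{\varrho\ge r\}$, and subtract their means. Applying Lemma \ref{L3}(a) with $q=4$ to the first part and with $q=400$ to the second, we get
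\begin{equation}\label{6.3}
\Big(r^{-2}\int_{\varrho<r}(|P|^4+|F|^4)\Big)^{1/4}\lesssim Mr^{-\eps}.
\end{equation}
By Lemma \ref{L3}(b), the scale-invariant $W^{2,4}$ norm of $w$ at the scale $r$ is $O(1+Mr^\beta)$.

Put $\sigma=5Ra$, $W=(1-\chi_\sigma)w$ and $\hat P=(1-\chi_\sigma)P$. These functions do not depend on the chart. We regard them as functions on the half-disc $B_1^+$. For $\varphi$ vanishing near $|x|=1$, equation \eqref{3.3} gives
\begin{equation}\label{6.4}
\int\nabla W\cdot\nabla\varphi=\int\big(\hat P\varphi+g\cdot\nabla\varphi+\Xi\varphi\big),
\end{equation}
where $g=\nabla W-(1-\chi_\sigma)L_z$ and $\Xi=L_z\cdot\nabla\chi_\sigma$. We have $|g|\lesssim|\nabla w|^2$ for $|x|\ge2\sigma$, and $|g|+a|\Xi|\lesssim1$ for $|x|\le2\sigma$. The number $\cF=\int\Xi$ is the force with which the neck pulls the droplet.

\begin{lemma}\label{L6}
(a) As $a\to0$, we have $a^{-1}(w-w_H)(a\,\cdot)\to0$ in $C^1$ on bounded sets, and $\cF=(\pi+o(1))a$.

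(b) $|\nabla w|\lesssim a/\varrho+M\varrho^\beta$.

(c) $w\le-\frac a2\log(|x|/a)+C_M(a+|x|^{1+\beta})$ for $2\sigma\le|x|\le1/4$.

(d) $\nn w\le3\delta/4$ in all charts with $|\alpha/a-1|\le2\kappa$.
\end{lemma}

\begin{proof}
(a) The rescaled functions are compact in $C^1_{loc}$, and their pressures tend to zero by \eqref{6.3}. Every limit satisfies the assumptions of Lemma \ref{L2}(c) and has a neck of size one, so it is $H$. For the hairpin, the flux of $L_z$ is the same through all half-circles in the flat part. By \eqref{2.1} it gives $\cF=\pi a$.

(b) Extend $\chi_{1/2}W$ evenly to the plane, and represent it by the Newtonian potential of the sources in \eqref{6.4} and of the cut-off terms. Average the kernel $\log|x-x'|$ over $\pm x'$. If $|x|\ll|x'|$, its $x$-gradient is $O(|x|/|x'|^2)$ and its mixed second derivatives are $O(|x|/|x'|^3)$. If $|x'|\ll|x|$, they are $O(1/|x|)$ and $O(|x'|/|x|^3)$ respectively. For $|x|\approx|x'|$ we use the $L^2$ bound for singular integrals.

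Let $\gamma(r)$ be the $L^2$ average of $\nabla W$ over $|x|\approx r$. For dyadic $r\in[\sigma,1/4]$ we obtain from \eqref{6.3}
\[
\gamma(r)\le C\Big(\frac ar+Mr^\beta\Big)+C'\delta\sum_{r'}\min\Big\{\frac r{r'},\frac{r'^3}{r^3}\Big\}\gamma(r'),
\]
with an absolute constant $C'$. Divide by $a/r+Mr^\beta$ and take the maximum. Since $\beta<1$ and $\delta$ is small, the sum is absorbed. Lemma \ref{L3}(b) turns the resulting bound into a pointwise one.

(c) Let $\overline w(r)$ be the mean of $w$ over the half-circle of radius $r\ge2\sigma$. Radial test functions in \eqref{6.4} give
\[
\pi r\overline w'(r)=-\cF-\int_{B_r^+}\hat P+O\big(r(a/r+Mr^\beta)^2\big).
\]
Integrate from $2\sigma$, where $\overline w=O(a)$. By (b), the oscillation of $w$ on the half-circle is $O(a+Mr^{1+\beta})$.

(d) Take $R'$ large and then $r_1$ small. For $|x|\le R'a$ use (a). For $R'a\le|x|\le r_1$ use (b) and its integral. For $|x|\ge r_1$ the difference $w(t)-w_0$ is bounded in $W^{2,4}$ and is $O(Mt_1)$ in $L^2$. So it is small in $C^1$ there.
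\end{proof}

\begin{lemma}\label{L7}
For all $\eta,R'>0$ there is a constant $C$, independent of $M$, such that for small $t_1$
\begin{equation}\label{6.5}
\|\nabla v\|_{L^2(\varrho<R'a)}+a^{-1}\|v\|_{L^2(\varrho<R'a)}\le\eta X+Ca\|k\nabla\Pi\| .
\end{equation}
Moreover, $X^2\le C(Q+b^2+\|v\|^2_{L^2(\sO)})$ for an absolute constant $C$.
\end{lemma}

\begin{proof}
We argue by contradiction. Rescale so that $a=1$ and $X=1$. By Lemma \ref{L6}(a) the coefficients converge to those of the hairpin. The velocities converge weakly in $H^1_{loc}$ to a function with square integrable gradient. By \eqref{3.1} this function corresponds to some $e\in\cH$, and its second variation is $\frac12Q_H(e)$.

If \eqref{6.5} fails, then $\|k\nabla\Pi\|\to0$ along the sequence. By Lemma \ref{L3}(c), $\Pi$ converges in $L^2_{loc}$ to a constant. Testing the limit equation with $\chi_r$, $r\to\infty$, shows that this constant is zero. So $e$ lies in the kernel of $Q_H$, and $e=0$. By the Caccioppoli inequality the velocities tend to zero strongly in $H^1_{loc}$, which is a contradiction.

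If the second inequality fails, then $Q+C(b^2+\|v\|^2_{L^2(\sO)})\le o(1)$ with $C\to\infty$. Since $Q$ is bounded, $b\to0$ and $\|v\|_{L^2(\sO)}\to0$. By lower semicontinuity $Q_H(e)\le0$, and $\int e\ell=0$. So $e=0$ again. Then the lower order terms in $Q$ tend to zero and $\liminf Q>0$, a contradiction.
\end{proof}

\begin{lemma}\label{L8}
We have
\begin{equation}\label{6.6}
\cQ'\le-c\cD+CM^2a^\beta X^2 .
\end{equation}
While $\cQ\le-\frac12a^{2\beta}$, the function $a^{-2\beta}\cQ$ is strictly decreasing and $b\ne0$.
\end{lemma}

\begin{proof}
Put $Y=X+a\|k\nabla\Pi\|$. Summing Lemma \ref{L3}(c) over balls of radius $ca$ gives $\|v_*\|_4\lesssim a^{-1/2}Y$. Also $\|F\|_4\lesssim M$. So \eqref{4.2} with $m=1$ yields
\[
\alpha^2Q'\le-c\alpha^2\|k\nabla\Pi\|^2+C(M^2a+aX)Y^2 .
\]
The time derivative of the weight $\varpi(\alpha/a)$ contributes $O(a|a'|X^2)$. Now \eqref{6.6} follows from \eqref{5.1} and \eqref{6.2}.

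By \eqref{3.2} and \eqref{6.5}, $Q\ge cX^2-Ca^2\|k\nabla\Pi\|^2-CM^2$ in each chart. Suppose that $\cQ\le-\frac12a^{2\beta}$. Then $X^2\gtrsim a^{-2\eps}\gg M^2$, and averaging gives $\cD\gtrsim X^2$. Thus $a^{2\beta}(a^{-2\beta}\cQ)'\le-cX^2+CM^2a^\beta X^2<0$. In some chart $Q<0$, so Lemma \ref{L7} gives $b^2\gtrsim X^2-CM^2>0$.
\end{proof}

The bound \eqref{6.1} allows a logarithmic singularity of $v$ at a small neck. The next lemma rules it out in the limit.

\begin{lemma}\label{L9}
Let $r\le1/4$ and $Mr^\beta\le1$. Let $\sigma\le r$ on a time interval $I$ of length at most $r^2$. Then $\int_I\int_{\sigma<|x|<r}|\nabla v|^2\lesssim M^2r^{2\beta}$.
\end{lemma}

\begin{proof}
Put $m=\chi_r$ and $\mathcal I=\int mk^2A\nabla P\cdot\nabla P$. This localised dissipation does not depend on the chart. Test \eqref{3.4} with $m\Pi$ and use \eqref{4.1}:
\[
\mathcal I'=-2E''(w)\big(v,\;mv+k^2A\nabla P\cdot\nabla m\big)+\int mk^2A_t\nabla P\cdot\nabla P .
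\]
By \eqref{6.1}, \eqref{6.3} and Lemma \ref{L3}(d), the terms with $\nabla m$ are $O(M^2r^{-2\eps})$. Summation over dyadic annuli bounds the last integral by $CM^3r^{1-3\eps}\le CM^2r^{-2\eps}$. Hence
\[
\mathcal I'\le-c\|\nabla v\|^2_{L^2(|x|<r)}+Ca^{-2}\|v\|^2_{L^2(\sN)}+CM^2r^{-2\eps}.
\]
We have $X^2\lesssim\|\nabla v\|^2_{L^2(|x|<r)}+a^{-2}\|v\|^2_{L^2(\sN)}+M^2r^{-2\eps}$. So \eqref{6.5} allows us to replace the middle term by $Ca^2\|k\nabla\Pi\|^2$. Average over the charts and add a large multiple $K$ of \eqref{6.6}. Since $M^2a^\beta X^2\lesssim M^4a^{1-3\eps}\le1$, we get
\[
(\mathcal I+K\cQ)'\le-c\|\nabla v\|^2_{L^2(\sigma<|x|<r)}+CM^2r^{-2\eps}.
\]
It remains to integrate and to use $\mathcal I+|\cQ|\lesssim M^2r^{2\beta}$.
\end{proof}

\begin{proposition}\label{P10}
For every $C_1$ there is an $M$ with the following property, for all small $t_1$. If a solution is $M$-regular on $[0,T]$ and $\cQ\ge-a^{2\beta}$ there, then \eqref{6.1} holds with $M/C_1$ in place of $M$.
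\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence of solutions with $M\to\infty$, and with $t_1\to0$ as fast as we please in terms of $M$, such that the left side of \eqref{6.1} exceeds $Mr^{-\eps}/C_1$ at some $(r,t_0)$. By \eqref{5.2}, the initial velocity divided by $M$ tends to zero. Passing to a subsequence, we have one of three cases.

\emph{Case 1: $r\ge t_1^{1/4}$.} At the scale $r$ the whole time interval has length at most $t_1^{1/2}$. By Lemma \ref{L5} the left side of \eqref{6.1} is at most $(CM_0+C_Mt_1^{1/4})r^{-\eps}$. This is a contradiction.

\emph{Case 2: $r\le t_1^{1/4}$ and $r/a(t_0)\to\infty$.} Consider $M^{-1}r^\eps(v,P)(rx,t_0+r^2t)$. By \eqref{6.2} the neck shrinks to the origin on bounded time intervals. By Lemma \ref{L6}(b), $A$ and $L_{zz}$ tend to $I$ away from the origin. By \eqref{6.1}, \eqref{6.3}, Lemma \ref{L5} and the Aubin--Lions lemma, the velocities converge strongly in $L^2_{loc}$ away from the origin, and the pressures converge weakly.

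The limit satisfies $v=\dv(x_2^2\nabla P)$ and $P_t=-\Delta v$, with the Neumann condition, in the punctured half-plane for $t\le0$. If the initial time stays at a finite distance, the limit has zero initial data, and we extend it by zero. By Lemma \ref{L5}, $v\not\equiv0$.

Up to the origin we have $P\in L^\infty\cV_{loc}$ by \eqref{6.3}, and $v\in L^2H^1_{loc}$ by Lemma \ref{L9}. Since a point has zero capacity, both equations hold across the origin. After mollification in $t$, the function $v$ solves \eqref{4.3} with the regularity required in Lemma \ref{L5}. That lemma, applied in half-balls of radius $\Lambda$, and \eqref{6.1} give
\[
\|\nabla v\|_{L^2(B_\Lambda^+)}+\Lambda^{-1}\|v\|_{L^2(B_\Lambda^+)}\lesssim\Lambda^{-\eps}.
\]
Letting $\Lambda\to\infty$ we find $v\equiv0$, a contradiction.

\emph{Case 3: $r/a(t_0)$ is bounded.} Rescale so that $a(t_0)=1$, and normalise $v$ by the factor $M^{-1}a(t_0)^\eps$. On bounded time intervals $a\to1$ and $X\lesssim1$. The part of $X$ coming from $\{\varrho>R'\}$ is $O(R'^{-\eps})$. So for every $\eta>0$, Lemmas \ref{L7} and \ref{L8} and the assumption on $\cQ$ give
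\[
X\le\eta+C_\eta\cD^{1/2},\qquad\cQ'\le-c\cD+o(1),\qquad-o(1)\le\cQ\lesssim X^2 .
\]
Let $\Lambda$ be large. If $t_0\le\Lambda$, put $t'=0$, so that $\cQ(t')=o(1)$. Otherwise there is a $t'\in[t_0-\Lambda,t_0-1]$ with $\cD(t')\lesssim1/\Lambda$, so that $\cQ(t')\lesssim\eta^2+C_\eta^2/\Lambda$. In both cases $c\int_{t'}^{t_0}\cD\le\cQ(t')+o(1)$.

Since $\eta$ and $\Lambda$ are arbitrary, the integral of $\cD$ over $[(t_0-1)_+,t_0]$ tends to zero. Then so does the integral of $X^2$. By Lemma \ref{L5}, $v(t_0)\to0$ in $H^1_{loc}$, a contradiction.
\end{proof}

We now fix $M$ according to Proposition \ref{P10}, with a large $C_1$ to be specified in Section \ref{s9}. Below, constants may depend on $M$.

\section{A model problem in the half-plane.}\label{s7}

Put $\cM=-\dv(x_2^2\nabla\,\cdot)$ in $\{x_2>0\}$. Its energy space has the norm $\|x_2\nabla\Theta\|$, which controls $\|\Theta\|$ by Hardy's inequality. For $\psi\in C_0^\infty(\mathbb R^2)$ consider the backward problem
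\begin{equation}\label{7.1}
V=\cM\Theta,\qquad-\int\Theta_t\varphi+\int\nabla V\cdot\nabla\varphi=\int\psi(x_1,t)\varphi(x_1,0)\,dx_1,
\end{equation}
with $\Theta=0$ for large $t$. It is uniquely solvable by Lions' theorem, with the energy estimate obtained by taking $\varphi=V$.

Suppose that $u$ vanishes for large negative $t$ and satisfies
\begin{equation}\label{7.2}
\begin{gathered}
u_t+\cM p=\dv(x_2f)+f_0,\\
\int\nabla u\cdot\nabla\varphi=\int\big(p\varphi+g\cdot\nabla\varphi+(g_0+\Xi)\varphi\big).
\end{gathered}
\end{equation}
Differentiating $\int u\Theta$ in time, we obtain
\begin{equation}\label{7.3}
\iint\psi\,u|_{x_2=0}=\iint\big(g\cdot\nabla V+(g_0+\Xi)V-x_2f\cdot\nabla\Theta+f_0\Theta\big).
\end{equation}

Let $\Sigma_r=\{r\le\max(|x|,|t|^{1/2})\le2r,\ t\le0\}$ for $r>1$, and let $\Sigma_1$ be the whole cylinder of size $2$. Put $q=200$. Let $|g|_r(t)=(r^{-2}\int|g|^qdx)^{1/q}$, where the integral is over the section of $\Sigma_r$ at the time $t$.

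\begin{lemma}\label{L11}
Let $\psi$ be supported in $[-1,1]\times[-1,0]$.

(a) For $j=0,2$ and $r\ge1$,
\begin{gather*}
\sup_t\big(|\partial_1^jV|_r+|\partial_1^j\Theta|_r+|x_2\nabla\partial_1^j\Theta|_r\big)\lesssim r^{-2-j},\\
\Big(r^{-2}\int|\nabla\partial_1^jV|_r^2\,dt\Big)^{1/2}\lesssim r^{-3-j}.
\end{gather*}

(b) For any $\psi\in C_0^\infty(\mathbb R^2)$ whose Fourier transform in $x_1$ is nonnegative, $V(0,t)\ge0$ for all $t$.
\end{lemma}

\begin{proof}
(a) We have $\Delta(x_2\Theta)=-V/x_2$, and $x_2\Theta$ vanishes on the boundary. By Hardy's inequality and the $W^{1,q}$ estimate for the Dirichlet problem, local bounds for $\Theta$ in $\cV$ and for $V$ in $H^1$ imply local bounds for $\Theta$ and $x_2\nabla\Theta$ in $L^q$. A bound for $\Theta_t$ in $L^2$ gives a bound for $V$ in $H^2_{loc}\subset W^{1,q}_{loc}$. For bounded $r$ the assertion now follows from the energy estimates for the derivatives of $\Theta$ in $t$ and $x_1$.

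For large $r$, rescale to $r=1$, so that $\psi$ is concentrated near the origin and bounded in $L^1$. Solve \eqref{7.2} with $g=\Xi=0$ and with $f,f_0,g_0$ of unit $L^2$ norm, supported in a slightly enlarged shell. Testing with $\cM^{-1}u$ bounds $u$ in $L^2H^1_{loc}$. Near the origin $u$ solves \eqref{4.3}. Apply Lemma \ref{L5} successively to its tangential derivatives, after mollification in $t$. It shows that $\partial_1^ju$ is bounded on $x_2=0$ near the origin.

By \eqref{7.3} with $\partial_1^j\psi$ in place of $\psi$, the functions $\partial_1^j(V,\Theta,x_2\nabla\Theta)$ are bounded in $L^2$ on the enlarged shell. There $V$ solves \eqref{4.3} with time reversed, and $\Theta_t$ plays the role of $\Pi$. Lemma \ref{L5} bounds $\partial_1^jV$ in $L^\infty H^1$ and $\partial_1^j\Theta_t$ in $L^2\cV$. The first paragraph finishes the proof.

(b) Take the Fourier transform in $x_1$, with frequency $\omega\ne0$. Let $\mathcal L=\omega^2-\partial_2^2$ with the Neumann condition, and equip $H^1(\mathbb R_+)$ with the scalar product $(\mathcal L\,\cdot,\cdot)$. The operator $\mathcal A=\cM\mathcal L$ is self-adjoint and nonnegative in this space. Evaluation at $x_2=0$ is the scalar product with $e_\omega=|\omega|^{-1}e^{-|\omega|x_2}$. Problem \eqref{7.1} reads $-\hat V_t+\mathcal A(\hat V-\hat\psi e_\omega)=0$. Hence
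\[
\hat V(\omega,0,t)=\int_t^\infty\big\langle\mathcal Ae^{-(t'-t)\mathcal A}e_\omega,e_\omega\big\rangle\,\hat\psi(\omega,t')\,dt'\ge0 .
\]
The function $V(\cdot,0,t)$ is continuous, and it decays at infinity by the proof of (a). Its value at the origin is the integral of its Fourier transform.
\end{proof}

\section{The position of the contact line.}\label{s8}

\begin{proposition}\label{P12}
Let $t_1$ be small and let the solution be $M$-regular on $[0,T]$. Then $T<t_1$, and
\begin{equation}\label{8.1}
w(d,0,t)\le-\tfrac12\mu d^2\qquad\text{for }\sigma(t)\le d\le1 .
\end{equation}
The upper half of the droplet lies in $\{y_2>0\}$, so the droplet is embedded.
\end{proposition}

\begin{proof}
\emph{Step 1: the linear problem.} Put $Z=W-\mu\bar u$ and $\check P=\hat P-\mu P^0$. For $t<0$ we freeze $W$, $\bar u$, $Z$, $\check P$ and $a$ at their initial values. Put $r_*=t_1^{3/8}$, and multiply $(Z,\check P)$ by $\chi_{r_*}(x)\chi(t/r_*^2)$. By \eqref{3.4} and \eqref{6.4}, the resulting pair $(u,p)$ satisfies \eqref{7.2}. The force $\Xi$ is multiplied by the nonnegative time cut-off.

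Fix $t_0\le T$ and write $a=a(t_0)$. Consider the parabolic cylinder of size $r$ with top $(0,t_0)$, where $a\ll r\lesssim r_*$. By \eqref{6.2}, in this cylinder $a(t)\le\bar a:=a+Cr^{2-2\eps}\ll r$. Let $g_r,f_r,\dots$ denote the suprema in time of the $L^{q'}$ averages over $B^+_{2r}$, where $2/q'=2-\eps$. Leaving aside the terms produced by the last cut-off, we have
\begin{equation}\label{8.2}
g_r\lesssim(\bar a/r)^{2-\eps}+r^{2\beta},\qquad f_r+(f_0)_r\lesssim(\bar a/r+r^\beta)r^{-\eps}.
\end{equation}

Indeed, let $t\ge0$. Outside $B_{2\sigma}$ we have $|g|\lesssim|\nabla w|^2$, $f=(A-I)F$ and $f_0=0$, so Lemma \ref{L6}(b) and \eqref{6.3} apply. Inside $B_{2\sigma}$ we have $|g|\lesssim1$ and $|f|+|f_0|\lesssim|P|+|F|+|a'|$.

For $t<0$ we have $f=-x_2\nabla\check P(0)$. Outside the scale of the neck, $w_0-w_H-\mu\bar u=k\rho$. So $\check P(0)$ consists of the linear contribution of $k\rho$ and of terms which are at least quadratic in $w_H$, $\bar u$ and $k\rho$ and vanish when $w_0=w_H$. Hence the averages of $\check P(0)$ and $x_2\nabla\check P(0)$ are $O((\alpha_0/r+r)r^{-\eps})$.

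By Morrey's inequality, $\int\Xi V=\cF V(0)+O(\sigma^{2/q'}\|\nabla V\|_{L^q(B_{2\sigma})})$. This error is of the same kind as the contribution of $g$ in $B_{2\sigma}$.

Suppose that $V,\Theta$ obey the bounds of Lemma \ref{L11}(a) with $j=0$ on the shell of size $r$ about $(0,t_0)$. Then this shell contributes to \eqref{7.3}, apart from $\int\cF V(0,t)dt$, at most
\begin{equation}\label{8.3}
C\big(rg_r+r^2(f_r+(f_0)_r)\big)\lesssim\mathsf e(r):=r^{2.9}+a(a/r+r)^{0.9}.
\end{equation}

The terms produced by the cut-off lie in the shells with $r\approx r_*$, and they obey the same bound. At $t=0$ we have $|Z|+|x||\nabla Z|\lesssim\alpha_0\log\frac1{\alpha_0}+r_*^3$ there, and $\check P(0)$ was estimated above. These values contribute $O(r_*^{3-\eps})$. For $0\le t\le t_1$, estimate \eqref{6.1} and Lemma \ref{L5} bound the scale-invariant increments on the annulus $|x|\approx r_*$. They are $O(t_1r_*^{-\eps})$ for $Z$ and $r_*\nabla Z$, and $O(t_1^{1/2}r_*^{-1-\eps})$ for $\check P$ and $x_2\nabla\check P$. They act only during the fraction $t_1/r_*^2$ of the time. For the term with $\nabla V$ we gain the square root of this fraction, and for the others the fraction itself. So they contribute $O(t_1^{3/2}r_*^{-1-\eps})=O(r_*^{3-\eps})$.

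\emph{Step 2: averages.} Let $a^{0.6}\le d\le r_*/8$ and $\lambda=d^{1.05}$. Choose smooth probability densities $\eta_1$ on $[-1,1]$ and $\eta_2$ on $[-1,0]$, with $\hat\eta_1\ge0$. Put
\[
\psi=\lambda^{-3}\eta_1\Big(\frac{x_1}\lambda\Big)\eta_2\Big(\frac{t-t_0}{\lambda^2}\Big),\qquad[Z]_d=\iint Z(x_1,0,t)\,\psi(x_1-d,t).
\]
On the support of $\psi$ we have $a(t)=a+o(d^2)\ll\lambda$, by \eqref{6.2}. Also $\lambda^{1+\beta}=o(d^2)$. So Lemma \ref{L6}(c) gives
\begin{equation}\label{8.4}
[W]_0\le-a+o(d^2).
\end{equation}
Here and below, $o(\cdot)$ refers to $t_1\to0$ and is uniform.

\emph{Step 3: $T<t_1$.} Suppose that $T=t_1$. Take $t_0=t_1$ and $d=t_1^{1/2}$. This is allowed, since $a\lesssim d^{1.98}$. Apply \eqref{7.3} with this $\psi$. By Lemmas \ref{L6}(a) and \ref{L11}(b), the term $\int\cF V(0,t)dt$ is nonnegative. By \eqref{8.3}, summing over dyadic $r$,
\[
[Z]_0\ge-C\sum_{\lambda\le r\lesssim r_*}\mathsf e(r)=-o(t_1),
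\]
because $r_*^{2.9}=t_1^{1.0875}$. Since $[\bar u]_0=t_1+O(\lambda^2)$, we get $[W]_0\ge\mu t_1/2$. This contradicts \eqref{8.4}.

\emph{Step 4: the range $a^{0.6}\le d\le r_*/8$.} Apply \eqref{7.3} with the function $\psi-\frac12\psi(\cdot-d)-\frac12\psi(\cdot+d)$. Its Fourier transform is $\hat\psi\,(1-\cos\omega d)\ge0$, so the force again contributes a nonnegative term.

The solution of \eqref{7.1} is now a second difference in $x_1$. On shells with $r\ge4d$, Lemma \ref{L11}(a) with $j=2$ improves the bounds by the factor $(d/r)^2$. On the cylinder of size $4d$ we lose at most the factor $(d/\lambda)^3=d^{-0.15}$. As $Z$ is even in $x_1$ and $a/d\le d^{2/3}$,
\[
[Z]_0-[Z]_d\ge-Cd^{-0.15}\mathsf e(d)-C\sum_{d\le r\lesssim r_*}(d/r)^2\mathsf e(r)=-o(a+d^2).
\]
Since $[\bar u]_0-[\bar u]_d=d^2$, estimate \eqref{8.4} gives $[W]_d\le-a-\mu d^2+o(a+d^2)$.

It remains to pass to point values. Compare $w$ with its mean over the half-disc of radius $\lambda\le d/4$ about $(d,0)$. By Lemma \ref{L6}(b) and \eqref{6.1}, for $|x-(d,0)|\le\lambda$ and $|t-t_0|\le\lambda^2$,
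\begin{equation}\label{8.5}
|w(x,t)-w(d,0,t_0)|\lesssim\lambda\big((a+\lambda^{2-2\eps})/d+d^\beta\big).
\end{equation}
For $\lambda=d^{1.05}$ this is $o(a+d^2)$, which proves \eqref{8.1} in this range.

\emph{Step 5: the other ranges.} For $r_*/8\le d\le1$ use \eqref{8.5} with $\lambda=t_1^{1/2}$ and $t=0$. Its right side is $o(d^2)$, and $w_0(d,0)\le-\mu d^2$. For $R'a\le d\le a^{0.6}$ with $R'$ large, Lemma \ref{L6}(c) gives $w\le-a$, and $d^2\ll a$. For $d\le R'a$ use Lemma \ref{L6}(a). This proves \eqref{8.1}.

In the flat part the contact line is the graph $y_2=-w(y_1,0,t)$, so it lies above the axis. Near the neck it is $C^1$-close to the boundary of the hairpin, so it meets the axis only at the ends of the window. The image of $\Gamma\cap\sO$ lies at $t=0$ in a fixed compact subset of $\{y_2>0\}$, because there $w_0=-\mu x_1^2$. It moves by $o(1)$. Since $\Phi$ is a homeomorphism, it follows that $\Phi(\Omega)\subset\{y_2>0\}$.
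\end{proof}

\section{The proof of Theorem \ref{T1}.}\label{s9}

Fix a small $t_1$. For $\theta\in[\theta_-,\theta_+]$ let $T_\theta$ be the supremum of the times $T\le t_1$ such that the solution exists and is $M$-regular on $[0,T]$, with $\cQ>-a^{2\beta}$ on $[0,T)$. By \eqref{5.3}, $T_{\theta_\pm}=0$. By \eqref{6.2}, $a(t)$ has a limit as $t\to T_\theta$. We claim that this limit is zero for some $\theta$.

Suppose that it is positive for every $\theta$. By Lemma \ref{L6}(d) and Propositions \ref{P4} and \ref{P10}, each solution extends beyond $T_\theta$. The velocity is continuous in $H^1$ in a fixed chart, and the norms in different charts are comparable. We take $C_1$ larger than twice the comparison constant. Then the bounds defining $M$-regularity persist slightly beyond $T_\theta$. By Proposition \ref{P12}, $T_\theta<t_1$. Hence $\cQ=-a^{2\beta}$ at $T_\theta$. By Lemma \ref{L8}, $b(T_\theta)\ne0$, and $\cQ<-a^{2\beta}$ on some interval $(T_\theta,T']$.

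We show that $T_\theta$ and $b(T_\theta)$ are continuous in $\theta$. Let $\theta_n\to\theta$, and consider the interval $[0,\min(T_{\theta_n},T')]$. Apply the stability estimate of Proposition \ref{P4} successively in finitely many charts. Together with the $W^{2,4}$ bounds it shows that $w_n\to w$ uniformly in $C^1$ and that $a_n\to a$. The velocities are bounded in $L^\infty H^1$, and the $\Pi_n$ are bounded in $L^2\cV$. So $v_n\to v$ uniformly in $L^2$, and weakly in $H^1$ along convergent sequences of times.

Since $Q_n=\int\Pi_nv_n$, the integrals of $\cQ_n$ over time intervals converge to those of $\cQ$. As $\cQ_n\ge-a_n^{2\beta}$ up to $T_{\theta_n}$, we get $\limsup T_{\theta_n}\le T_\theta$. If $T_{\theta_n}\to T_*$ along a subsequence, then weak lower semicontinuity gives $\cQ(T_*)\le-a(T_*)^{2\beta}$, so $T_*\ge T_\theta$. Thus $T_{\theta_n}\to T_\theta$, and $b_n(T_{\theta_n})\to b(T_\theta)$ by the convergence in $L^2$.

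So $b(T_\theta)$ is a continuous function on $[\theta_-,\theta_+]$ without zeros. By \eqref{5.3} it has opposite signs at the endpoints. This contradiction proves the claim.

Take a $\theta$ for which $a(t)\to0$ as $t\to T:=T_\theta$. By Proposition \ref{P12} the droplet is embedded for all $t<T$, including $t=0$. It is $C^1$ up to the boundary and has finite dissipation. It is smooth inside by the interior regularity theory for uniformly parabolic equations. So it is a solution in the sense of Section 1.

Let another solution agree with it at some time. For a short time afterwards, the other solution is represented on the double of a chart by an admissible function with pressure in $L^2\cV$. By Proposition \ref{P4} the two solutions coincide there. This proves uniqueness.

Estimate \eqref{6.2} gives $a(t)\le C(T-t)^{1/(1+\eps)}\le C(T-t)^{99/100}$, and Lemma \ref{L6}(a) gives the convergence to the hairpin. This is (i). Assertion (ii) follows from admissibility, since $h\circ\Phi\approx k$.

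Finally, by \eqref{6.1} and the $W^{2,4}$ bounds, $w(t)$ converges in $C^1$ away from the origin to a function $w(T)$ on $\overline\Omega_0$. It satisfies $\nn{w(T)}\le\delta$ and, by Lemma \ref{L6}(b), $|\nabla w(T)|\lesssim|x|^\beta$. So it defines a positive function $h(T)$ on a $C^1$ Jordan domain. By Proposition \ref{P12}, the boundary of this domain lies in $\{y_2>0\}$ except at the origin, near which it satisfies $y_2\ge\frac12\mu y_1^2$. Together with its mirror image, this domain is the set $\{h(T)>0\}$. The convergence $h(t)\to h(T)$ is uniform, because $h(y,t)\lesssim|y|+a(t)$ near the origin. This proves (iii) and completes the proof of Theorem \ref{T1}.

\end{document}
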